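# Polylogarithmic error in the hydrodynamic limit of the Borodin–Ferrari dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The height function of the Borodin–Ferrari growth model is known to follow the viscosity solution of a non-convex Hamilton–Jacobi equation, with error $o(L)$ on space-time scale $L$. We prove that the error is at most $\sqrt L(\log L)^\kappa$ for all macroscopic times and all Lipschitz profiles with uniformly non-extremal slopes. Before shocks appear the error is at most $(\log L)^\kappa$. The same polylogarithmic bound holds afterwards along every characteristic that stays in the smooth region. Thus the growth exponent is zero for general smooth initial profiles, as predicted for the anisotropic KPZ class.

## 1. Results

### The model

Put $e=e_1+e_2$. A *height function* is a map $h:\mathbb Z^2\to\mathbb Z$ such that
$$\eta_1(x)=h(x)-h(x-e_1),\quad \eta_2(x)=h(x)-h(x-e_2),\quad \eta_3(x)=1-h(x)+h(x-e)$$
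all lie in $\{0,1\}$. A site with $\eta_3(x)=1$ carries a particle. Particles on neighbouring diagonals interlace.

Each site has a rate-one Poisson clock. When the clock at an empty site $x$ rings, the first particle among $x+e,x+2e,\dots$ jumps to $x$, provided that interlacing is preserved. Equivalently, a ring at $x$ replaces $h$ by $h^x$, where
$$h^x(x+ie)=\min\big\{h(x+ie),\ \max(h(x-e_1),h(x-e_2))+i\big\},\qquad i\ge0,\tag{1.1}$$
and all other heights are unchanged. This is the dynamics of [BF], in the coordinates of [LT].

On the triangle $\mathbb T=\{\rho_1,\rho_2>0,\ \rho_1+\rho_2<1\}$ let
$$v(\rho)=\frac{\sin\pi\rho_1\,\sin\pi\rho_2}{\pi\sin\pi(\rho_1+\rho_2)},\qquad V=\nabla v .$$
As in [LT], let $\phi_0$ be Lipschitz with gradient in a compact set $\mathcal A\subset\mathbb T$, which we may take convex. Let $H(x,t)$ be the process started from $\lfloor L\phi_0(x/L)\rfloor$. Let $\phi$ be the viscosity solution of
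$$\partial_t\phi+v(\nabla\phi)=0,\qquad \phi(\cdot,0)=\phi_0.\tag{1.2}$$

### Previous results

Legras and Toninelli [LT, Theorems 3.5 and 3.6] proved that $H(\lfloor L\xi\rfloor,Lt)=L\phi(\xi,t)+o(L)$ in two cases: smooth $\phi_0$ before the first shock, and convex $\phi_0$. Lerouvillois and Toninelli [LeT] removed both restrictions and obtained almost sure, locally uniform convergence. Theirs is the best general result that I know of. It is proved by compactness and gives no rate.

Fluctuation bounds of order $\sqrt{\log t}$ are known for the densely packed initial condition [BF] and for the stationary process [T, CFT]. The prediction that the whole anisotropic KPZ class has logarithmic fluctuations is due to Wolf [Wo].

### The new result

For $b>0$, call $(\xi,t)$ *$b$-regular* if there is a curve $\gamma:[0,t]\to\mathbb R^2$ ending at $\xi$ such that:

- on $\{(\xi',t'):0\le t'\le t,\ |\xi'-\gamma(t')|\le b\}$, the function $\phi$ is $C^1$ and its space-time gradient is $b^{-1}$-Lipschitz;
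- $\dot\gamma(t')=V(\nabla\phi(\gamma(t'),t'))$.

**Theorem.** There are absolute constants $\kappa,c>0$ with the following property. Let $\tau,b>0$ and $L\ge L_0(\mathcal A,\tau,b)$. With probability at least $1-e^{-c(\log L)^2}$, the following hold simultaneously for all $|\xi|\le\tau$ and $0\le t\le\tau$.

**(a)** $\ |H(\lfloor L\xi\rfloor,Lt)-L\phi(\xi,t)|\le\sqrt L\,(\log L)^\kappa$.

**(b)** If $(\xi,t)$ is $b$-regular, then $\ |H(\lfloor L\xi\rfloor,Lt)-L\phi(\xi,t)|\le(\log L)^\kappa$.

Under the hypotheses of [LT, Theorem 3.5], with $\tau$ less than the shock time, all points are $b$-regular for a single $b>0$ [LT, Proposition 3.4]. So (b) replaces the error $o(L)$ in that theorem by $(\log L)^\kappa$.

We do not optimize $\kappa$, and we do not claim that $\sqrt L$ is sharp in (a). The qualitative theorem of [LeT] also allows slopes with $\rho_1\rho_2=0$, for which we give no rate.

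### Method

Comparison with flat stationary surfaces, as in [LT], controls a region of width $\ell$ for a time of order $\ell$. We construct a curved random solution: a bump of height $(\log\ell)^3$ and width $\ell$. It travels along a characteristic and keeps its shape for a time $\ell^2/(\log\ell)^{O(1)}$. Such bumps serve as barriers.

The main input is Proposition 3.1. It says that the nonlinear part of the current, conditioned on the exterior of a box of size $r$, has mean $r^{-2}$ up to logarithms.

Several ideas are borrowed. Curved barriers were used for reversible tiling dynamics in [CMT]. Following a tilted measure in time is the idea of Yau's method [Y]. Multiscale Boltzmann–Gibbs estimates appear in [GJ]. Other sources are credited where they are used.

## 2. The stationary measures

### Conventions

In §§2–6 we fix $\rho\in\mathcal A$, and constants $c,C$ depend only on $\mathcal A$. Let $\ell$ be large and set
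$$\lambda=\log\ell,\qquad n=\lceil\lambda^8\rceil .$$
An event is *overwhelming* if it fails with probability at most $e^{-cn}$. Since $\ell^C=e^{o(n)}$, we may intersect polynomially many such events.

We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le n^{\kappa}Y$ for some absolute exponent $\kappa$ and all large $\ell$. Let $B_r=[-r,r]^2\cap\mathbb Z^2$, $\langle f,g\rangle=\sum_x f(x)g(x)$, and $\hat h(x)=h(x)-\rho\cdot x$.

Put $\rho_3=1-\rho_1-\rho_2$, $\alpha_i=\pi\rho_i$, $\alpha=(\alpha_1,\alpha_2)$ and $k_i=\sin\alpha_i$. Then
$$v=\frac{k_1k_2}{\pi k_3},\qquad V=\Big(\frac{k_2^2}{k_3^2},\frac{k_1^2}{k_3^2}\Big),\qquad k_3=k_2e^{\pm i\alpha_1}+k_1e^{\mp i\alpha_2}.$$

### Dimers

The triangles $\mathsf w_x=\{x,x-e_1,x-e\}$ and $\mathsf b_x=\{x,x-e_1,x+e_2\}$ are the white and black vertices of a honeycomb graph whose faces are the points of $\mathbb Z^2$. Height functions modulo constants correspond to perfect matchings. The variables $\eta_1(x),\eta_2(x),\eta_3(x)$ indicate the edges $\mathsf w_x\mathsf b_x$, $\mathsf w_{x+e_1}\mathsf b_{x-e_2}$, $\mathsf w_x\mathsf b_{x-e_2}$, which have types 1, 2, 3.

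We use the Kasteleyn operator
$$(\mathsf Ku)(y)=u(y)+\tfrac{k_2}{k_1}u(y+e)-\tfrac{k_3}{k_1}u(y+e_2).$$
Its symbol is $1-e^{ip_2}\mu(p_1)$, where $\mu(p)=(k_3-k_2e^{ip})/k_1$. Write $G(x,y)=G(x-y)$ for its inverse, with $x$ white and $y$ black. Integrating out $p_2$ gives
$$G(x)=\frac1{2\pi}\int_{|p|<\alpha_1}e^{ipx_1}\mu(p)^{-x_2}\,dp\qquad(x_2\le0).\tag{2.1}$$
For $x_2>0$ one takes minus the integral over the complementary arc. An analogous formula follows by integrating out $p_1$. In particular, $|G(x)|\le C/(1+|x|)$ and $G(te_1)=\sin(\alpha_1t)/(\pi t)$.

Let $\pi_\rho$ be the ergodic Gibbs measure of slope $\rho$, with expectation $E$. We use the following standard facts [K, KOS].

- Given the heights outside a box, the heights inside are uniformly distributed.
- The measure is the local limit of the dimer measures on large tori with edge weights $k_1,k_2,k_3$.
- Edges $\mathsf w_{x_i}\mathsf b_{y_i}$ are all present with probability $\prod_i\mathsf K(y_i,x_i)\det[G(x_i,y_j)]$.

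Thus $\eta_1$ on a row, $\eta_2$ on a column and $\eta_3$ on a diagonal are discrete sine processes. Their counts in an interval are sums of independent Bernoulli variables [HKPV], with logarithmic variance. Hence
$$Ee^{\theta(\hat h(x)-\hat h(y))}\le(2+|x-y|)^{C(\theta)},\qquad \pi_\rho\big(\eta_3(ie)=0,\ 1\le i\le m\big)\le e^{-\rho_3m}.\tag{2.2}$$

If $f$ is supported in a translate of $B_s$, with $s\ge2$ and $\|f\|_\infty\le1$, then
$$Ee^{\langle f,\eta_i-\rho_i\rangle}\le\exp\big(C\|f\|_\infty^2s^2\log s\big),\qquad i=1,2.\tag{2.3}$$
For $i=1$, this follows from $Ee^{\langle f,\eta_1\rangle}=\det(1+X)$ with $X=(e^f-1)G$ restricted to the box, and from $|\det(1+X)|\le\exp(\operatorname{Tr}X+\frac12\|X\|_{HS}^2)$. The case $i=2$ is symmetric.

### Conditioning on the exterior of a box

Let $\mathcal F_r$ be generated by the edges that border no face of $B_r$. Given $\mathcal F_r$, we see a uniform perfect matching of a finite graph $\mathcal H$. This graph is the union of the hexagons of $B_r$, with some vertices of the outer face deleted.

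The conditional measure is determinantal, with $G$ replaced by $G_r=(\mathsf K|_{\mathcal H})^{-1}$ [K].

**Lemma 2.1.** For $x,y\in B_{r-2}$ we have $E|G_r(x,y)|\le C$.

*Proof.* Let $Z$ denote a weighted matching count, and $Z(x,y)$ the count with $\mathsf w_x,\mathsf b_y$ deleted. By Cramer's rule, $|G_r(x,y)|\le CZ_{\mathcal H}(x,y)/Z_{\mathcal H}$. This ratio is a local function. Its mean on the $N\times N$ torus is at most $Z_N(x,y)/Z_N$. It suffices to bound the latter uniformly in large $N$.

The edges of types 2 and 3 form $N$ cycles. Between consecutive cycles, record the set of vacant type-1 edges. On sets of size $m$, the transfer matrix $M$ is $k_1^{N-m}\bigwedge^m(k_3+k_2\Sigma)$. Here $\Sigma$ is the cyclic shift, signed so that $\Sigma^N=(-1)^{m-1}$.

Up to a factor $k_1^{\pm1}$, deleting a vertex inserts an operator that adds or removes a prescribed element of the set. Such an operator has norm one. Hölder's inequality for Schatten norms gives
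$$Z_N(x,y)\le C\operatorname{Tr}|M|^N\le C\sum_{\epsilon=\pm1}\ \prod_{\zeta^N=\epsilon}\big(|k_3+k_2\zeta|^N+k_1^N\big).$$

For all signs $\epsilon,\epsilon'$, the product $\prod_{\zeta^N=\epsilon}((k_3+k_2\zeta)^N+\epsilon'k_1^N)$ is a signed count of weighted torus matchings [KOS, §3]. Its modulus is therefore at most $Z_N$.

To compare the two products, let $u_\zeta$ be the ratio of the smaller to the larger, in modulus, of $(k_3+k_2\zeta)^N$ and $k_1^N$. Then
$$|u_{e^{ip}}|\le\exp\big(-cN\operatorname{dist}(p,\pm(\pi-\alpha_1))\big).$$
Choose $\epsilon'$ so that $\operatorname{Re}(\epsilon'u_\zeta)\ge0$ for the conjugate pair nearest these two angles. The other distances are at least $\pi/N$ and grow in arithmetic progression. Hence $\prod_\zeta|1+\epsilon'u_\zeta|/(1+|u_\zeta|)\ge c$, which proves the lemma. ∎

For a function $F$ of the height gradients, put
$$\nabla_xF=F(h^x)-F(h),\qquad \mathcal D(F)=\sum_xE(\nabla_xF)^2 .$$

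**Lemma 2.2.** $E\operatorname{Var}(F\mid\mathcal F_r)\le Cr^2\sum_{x\in B_r}E(\nabla_xF)^2$.

*Proof.* This is Wilson's argument [Wi]. Fix the exterior and resample each particle, at rate one, uniformly among its allowed positions. Each transition is a move (1.1) with $x\in B_r$, or its inverse, and has rate at most one. So it suffices to show that this reversible chain has spectral gap at least $c/r^2$.

Common uniform variables give an order-preserving coupling. For two ordered configurations, let $U_d\ge0$ be the total difference of particle positions on the diagonal $x_2-x_1=d$.

A resampled particle has as its mean the midpoint of its allowed interval. One endpoint is given by the maximum of its two left neighbours, and the other by the minimum of its two right neighbours. Clipping by the box can only reduce the differences between the two configurations. Since $\max+\min$ equals the sum, the drift of $U_d$ is at most $\frac12(U_{d-1}+U_{d+1})-U_d$.

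Thus the mean of $\sum_{|d|\le2r}\cos(\frac{\pi d}{4r+2})U_d$ decays at rate at least $c/r^2$. Coupling the highest and lowest configurations gives the gap. ∎

Let $S_x$ be the diagonal segment lowered by a ring at $x$; it may be empty. The rate at which $h(y)$ decreases is
$$j(y)=\#\{x:y\in S_x\}=\sum_{k\ge1}\prod_{i=0}^{k-1}\eta_1(y-ie)\eta_2(y-ie).$$
It has exponential tails by (2.2). The next lemma adapts an identity of Chhita and Ferrari [CF].

**Lemma 2.3.** For $|y|\le1$ and $2n\le r\le\ell^6$, overwhelmingly
$$E[j(y)\mid\mathcal F_r]=\tfrac{k_2}{k_3}|G_r(y+e_1,y)|+O(e^{-cn}).$$

*Proof.* The vertices $\mathsf w_{y+e_1}$ and $\mathsf b_y$ are opposite corners of the face $y$. Let $\mathcal N$ be the set of perfect matchings of $\mathcal H$ with these two vertices deleted. Let $\mathcal M$ be the set of perfect matchings of $\mathcal H$.

Since the deleted vertices share a face, all terms of the cofactor have the same sign. Compared with $\mathcal M$, matchings in $\mathcal N$ have one more edge of type 3 and one fewer of each other type. Therefore
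$$\tfrac{k_2}{k_3}|G_r(y+e_1,y)|=|\mathcal N|/|\mathcal M|.$$

Call the type-3 edges of $\mathcal H$ at $y,y-e,\dots$ *left edges*, and those at $y+e,y+2e,\dots$ *right edges*. There are $k_*\ge n$ left edges.

Suppose that the first occupied left edge of a matching in $\mathcal N$ is at $y-(k-1)e$. Each earlier vacant left edge forces the matching at both its endpoints. This produces an alternating path that joins the deleted vertices around the faces $y,\dots,y-(k-1)e$. Switching along this path is a bijection onto the matchings in $\mathcal M$ with $j(y)\ge k$. Summing over $k$, these matchings contribute $E[\min(j(y),k_*)\mid\mathcal F_r]$ to $|\mathcal N|/|\mathcal M|$.

Count white and black vertices on one side of the diagonal through $y$. This shows that a matching in $\mathcal N$ has one more type-3 edge on that diagonal than a matching in $\mathcal M$. So if it has no occupied left edge, it has an occupied right edge. The mirror-image switch maps such matchings, at most $Cr$-to-one, to matchings in $\mathcal M$ with no occupied left edge.

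By (2.2), both this remainder and $E[(j(y)-k_*)_+\mid\mathcal F_r]$ have mean at most $e^{-cn}$. Markov's inequality finishes the proof. ∎

## 3. A conditional local law

Define the linear and nonlinear parts of the current by
$$D\hat h(y)=V_1\big(\hat h(y)-\hat h(y-e_1)\big)+V_2\big(\hat h(y+e_2)-\hat h(y)\big),\qquad J=j-v-D\hat h .$$
Equivalently,
$$J(y)=j(y)-v-(V_1-V_2)(\eta_1(y)-\rho_1)+V_2(\eta_3(y+e_2)-\rho_3).\tag{3.1}$$
Let $\Delta_1$ be the second difference in direction $e_1$, and set
$$\bar J=J+\Delta_1J/(4k_1^2).$$
The operator $1+\Delta_1/(4k_1^2)$ annihilates $e^{\pm2i\alpha_1y_1}$.

**Proposition 3.1.** There is an absolute $\kappa_0$ such that, for $n^{\kappa_0}\le r\le\ell^6$, the following hold overwhelmingly.

1. The kernel $R=G_r-G$ satisfies $R(ae_1,be_1)\prec1/r$ for $|a|,|b|\le\sqrt r$.
2. $E[\bar J(0)\mid\mathcal F_r]\prec r^{-2}$.

We need two elementary lemmas. Recall Markov's inequality for a polynomial $q$ of degree $m$ on a cube $Q$ of side $s$: in sup norms,
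$$\|\nabla q\|_Q\le Cm^2s^{-1}\|q\|_Q.\tag{3.2}$$

**Lemma 3.2.** Let $Q\subset\mathbb R^d$, $d\le4$, have side $s\ge Cm^2$. Let $f=\sum_\omega e^{i\omega\cdot x}q_\omega(x)$, where $\deg q_\omega\le m$ and the frequencies are $c$-separated modulo $2\pi$. Then
$$\max_\omega\|q_\omega\|_Q\le C\min\Big\{\max_{Q\cap\mathbb Z^d}|f|,\ \ m^{2d}s^{-d}\sum_{Q\cap\mathbb Z^d}|f|\Big\}.$$

*Proof.* Normalize the left side to be one, and choose a frequency $\omega$ and a point attaining it. On a subcube of side $\epsilon s/m^2$ containing that point, every $q_{\omega'}$ varies by $O(\epsilon)$. The lattice average of $e^{-i\omega\cdot x}f$ over this subcube therefore has modulus at least $1-C\epsilon-Cm^2/(\epsilon s)$. This is at least $\frac12$ for a suitable constant $\epsilon$. ∎

**Lemma 3.3.** If $|y|_\infty=d\ge Cm$, there are polynomials $q_\pm$ of degree at most $m$ such that
$$G(y+x)=\sum_{\sigma=\pm}e^{i\sigma\alpha\cdot x}q_\sigma(x)+O(e^{-m})\qquad\text{for }|x|\le cd .$$

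*Proof.* Assume $|y_2|=d$; otherwise use the analogous formula in the other coordinate. In (2.1), let $t$ be the distance from $p$ to the nearest endpoint $\sigma\alpha_1$. On the arc of integration, $|\mu(p)^{-y_2}|\le e^{-c'dt}$. The part where $t$ exceeds a small constant contributes $O(e^{-c''d})$ to $G(y+x)$.

On the remaining part, $e^{ipx_1}\mu(p)^{-x_2}=e^{i\sigma\alpha\cdot x}e^{\zeta}$, where $\zeta$ is linear in $x$ and $|\zeta|\le Ct|x|$. Replace $e^\zeta$ by its Taylor polynomial of degree $m$. The error is at most $e^{-m}e^{3|\zeta|}$. For $|x|\le cd$, the factor $e^{-c'dt}$ absorbs $e^{3|\zeta|}$. ∎

*Proof of Proposition 3.1.* None of the exponents below depends on $\kappa_0$, which is chosen last.

**Step 1: polynomial approximation.** By Lemma 2.1, overwhelmingly $|G_r|\le e^{2n}$ on $B_{r-2}^2$. Away from the boundary, $\mathsf KR=R\mathsf K=0$.

Let $\tilde R$ be $R$ cut off to $B_{r/2}^2$. Then $\tilde R=G(\mathsf K\tilde R\mathsf K)G$. The middle factor is $O(e^{2n})$, and it vanishes unless both arguments are within distance 2 of the boundary of $B_{r/2}$.

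Apply Lemma 3.3 to both outer factors, with $m=10n$. For $|x|,|y|\le r_1:=cr$ we obtain
$$R(x,y)=\sum_{\sigma,\sigma'=\pm}e^{i\alpha\cdot(\sigma x-\sigma'y)}R_{\sigma\sigma'}(x,y)+O(e^{-7n}).\tag{3.3}$$
The $R_{\sigma\sigma'}$ are polynomials of degree $O(n)$, and they are $O(e^{2n})$ by Lemma 3.2. Define polynomials of two real variables by
$$\Gamma_{\sigma\sigma'}(a,b)=\sigma1_{\sigma=\sigma'}+2\pi i(a-b)R_{\sigma\sigma'}(ae_1,be_1).$$
Write $|\Gamma|$ for the largest modulus of the four entries.

**Step 2: a bound on products.** We claim that overwhelmingly
$$|\Gamma(a,b)|\,|\Gamma(b,a)|\prec1\qquad\text{for }|a|,|b|\le r_1/2.\tag{3.4}$$
Each product of two entries is a polynomial of degree $O(n)$. By (3.2), it suffices to treat integers with $|a-b|\ge r/n^3$, because these pairs are $O(r/n^3)$-dense in the square.

Fix such a pair and put $s=\lfloor cr/n^3\rfloor$, with $c$ small. For $x\in ae_1+B_{2s}$ and $y\in be_1+B_{2s}$, Lemma 3.3 and (3.3) give
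$$G_r(x,y)=\sum_{\sigma,\sigma'} e^{i\alpha\cdot(\sigma x-\sigma'y)}P_{\sigma\sigma'}(x,y)+O(e^{-7n}),$$
where $P_{\sigma\sigma'}=R_{\sigma\sigma'}+1_{\sigma=\sigma'}q_\sigma(x-y)$. There is a similar expansion of $G_r(y,x)$, with polynomials $P'_{\sigma\sigma'}$.

Since $2\pi it\,G(te_1)=\sum_\sigma\sigma e^{i\sigma\alpha_1t}$, Lemma 3.2 gives $2\pi it\,q_\sigma(te_1)=\sigma+O(e^{-9n})$. Consequently, at $(x,y)=(ae_1,be_1)$,
$$\Gamma(a,b)=2\pi i(a-b)P+O(e^{-9n}),\qquad\Gamma(b,a)=2\pi i(b-a)P'+O(e^{-9n}).\tag{3.5}$$

Let $f(x,y)$ be the product of the two expansions, without their error terms. The determinantal formula gives
$$f(x,y)=-\operatorname{Cov}(\eta_1(x),\eta_1(y)\mid\mathcal F_r)+O(e^{-5n}).$$
In each variable, $f$ is an exponential polynomial of degree $O(n)$ with frequencies $0,\pm2\alpha$. These frequencies are uniformly separated modulo $2\pi$, because $\alpha_1$ and $\alpha_2$ cannot both approach $\pi/2$.

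By Lemma 3.2 and Hahn–Banach, evaluation at the origin on this translation-invariant space is represented by a deterministic real kernel $\chi$ on $B_s$, with $\|\chi\|_\infty\le Cn^4/s^2$. Put
$$\Xi_x=\sum_u\chi(u)(\eta_1(x+u)-\rho_1).$$
For $x\in ae_1+B_s$ and $y\in be_1+B_s$, it follows that
$$f(x,y)=-\operatorname{Cov}(\Xi_x,\Xi_y\mid\mathcal F_r)+O(e^{-4n}).$$

Let $\varsigma=\|\chi\|_\infty s\sqrt{\log s}$, so that $\varsigma\prec1/r$. By (2.3), $Ee^{|\Xi_x|/\varsigma}\le C$. So overwhelmingly $E[e^{|\Xi_x|/\varsigma}\mid\mathcal F_r]\le e^n$, which implies $E[\Xi_x^2\mid\mathcal F_r]\prec r^{-2}$. Hence $f\prec r^{-2}$. By Lemma 3.2, each of its nine coefficient polynomials is $O_\prec(r^{-2})$.

At a fixed point $(x,y)$, these nine numbers are the coefficients of the Laurent polynomial
$$\Big(\sum P_{\sigma\sigma'}X^\sigma Y^{-\sigma'}\Big)\Big(\sum P'_{\sigma\sigma'}Y^\sigma X^{-\sigma'}\Big).$$
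Laurent polynomials have no zero divisors. By compactness, the largest coefficient of this product is at least $c|P||P'|$. Thus $|P||P'|\prec r^{-2}$, and (3.5) gives (3.4).

**Step 3: a bound on each factor.** Fix $|b|\le r_1/4$ and let
$$p(t)=\Gamma_{++}(b+t,b)\,\Gamma_{++}(b,b+t).$$
Then $p(0)=1$, and $|p|\le n^{\kappa'}$ on $[-r_1/4,r_1/4]$ for an absolute $\kappa'$. Iterating (3.2) gives $|p^{(k)}(0)|\le n^{\kappa'}(Cn^2/r)^k$. So $p$ has no complex zero with $|t|\le r/n^{\kappa'+3}$.

The factor $\Gamma_{++}(b,b+t)$ equals $\prod_i(1-t/t_i)$, with $O(n)$ roots $t_i$, all of which are zeros of $p$. Its modulus is therefore at least $\frac12$ for $|t|\le2r_2$, where $r_2=r/n^{\kappa'+5}$.

Now (3.4) gives $|\Gamma|\prec1$ on $[-r_2,r_2]^2$. Since $R_{\sigma\sigma'}$ is a difference quotient of $\Gamma_{\sigma\sigma'}/(2\pi i)$, (3.2) yields
$$R^0(a,b):=R_{\sigma\sigma'}(ae_1,be_1)\prec1/r\qquad\text{on }[-r_2,r_2]^2 .$$
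For large $\kappa_0$ we have $r_2\ge\sqrt r\ge n^3$. This proves part 1.

**Step 4: cancellation in the current.** Put $R^1(a,b)=R_{\sigma\sigma'}(ae_1+e_2,be_1)$. The equation $\mathsf KR=0$ and Lemma 3.2 give
$$R^0(a,b)=k_1^{-1}e^{i\sigma\alpha_2}\big(k_3R^1(a,b)-k_2e^{i\sigma\alpha_1}R^1(a+1,b)\big)+O(e^{-7n}).$$
The two coefficients on the right sum to one. By (3.2), on $[-r_2,r_2]^2$,
$$R^0=R^1+O(n^2/r_2)\|R^1\|+O(e^{-7n}).$$
It follows that $R^1\prec1/r$, and then that $R^1-R^0\prec r^{-2}$. The gradients of $R^0$ and $R^1$ are also $O_\prec(r^{-2})$.

Thus, near the origin on these two rows, we may replace each $R_{\sigma\sigma'}$ in (3.3) by a constant $c_{\sigma\sigma'}$, at a cost $O_\prec(r^{-2})$.

Let $y\in\{0,\pm e_1\}$. Part 1 gives $G_r(y+e_1,y)=k_1/\pi+o(1)>0$. By Lemma 2.3 and (3.1),
$$E[J(y)\mid\mathcal F_r]=\tfrac{k_2}{k_3}R(y+e_1,y)-\tfrac{k_2^2-k_1^2}{k_3^2}R(y,y)-\tfrac{k_1}{k_3}R(y+e_2,y)+O(e^{-cn}).$$
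The terms with $\sigma=\sigma'$ cancel, because
$$k_2e^{i\sigma\alpha_1}-k_1e^{i\sigma\alpha_2}=\sin(\alpha_2-\alpha_1)=(k_2^2-k_1^2)/k_3 .$$
The terms with $\sigma\ne\sigma'$ are multiples of $e^{\pm2i\alpha_1y_1}$, so they vanish in $\bar J(0)$. This proves part 2. ∎

## 4. A Boltzmann–Gibbs estimate and integration by parts

**Proposition 4.1.** There are bounded functions $W_x$, translates of one another and of range $O(\ell^5)$, with two properties. First, $|\bar J(x)-W_x|\le\ell^{-9}$ overwhelmingly. Second,
$$E[F^2\langle W,w\rangle]\prec\|w\|_2\,\mathcal D(F)^{1/2}\tag{4.1}$$
for every finitely supported $w$ and every local $F$ with $EF^2=1$.

*Proof.* Let $M_{-1}$ be $\bar J(0)$ with $j$ replaced by $\min(j,n)$. This changes $\bar J(0)$ by at most $e^{-cn}$ in $L^1$. Take dyadic radii $r_i=2^ir_0$, from $r_0=\lceil n^{\kappa_0}\rceil$ up to $r_I\in[\ell^5,2\ell^5)$. Put $M_i=E[M_{-1}\mid\mathcal F_{r_i}]$.

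By Proposition 3.1, overwhelmingly $M_I\prec\ell^{-10}$ and $M_{i-1}-M_i\prec r_i^{-2}$ for every $i\ge0$. For $i=0$ this holds simply because $r_0\prec1$.

Set each difference $M_{i-1}-M_i$ to zero where its bound fails, and then subtract the conditional mean given $\mathcal F_{r_i}$. Call the result $U_i$. Then $\|U_i\|_\infty\prec r_i^{-2}$ and $E[U_i\mid\mathcal F_{r_i}]=0$. Also, $U_i$ differs from $M_{i-1}-M_i$ by at most $e^{-cn}$ in $L^1$. So $W_0=\sum_iU_i$ has the first property.

With $\bar F=E[F\mid\mathcal F_{r_i}]$, Lemma 2.2 gives
$$E[F^2U_i]=E[(F-\bar F)(F+\bar F)U_i]\prec r_i^{-1}\Big(\sum_{y\in B_{r_i}}E(\nabla_yF)^2\Big)^{1/2}.$$
Translate by $x$, multiply by $w(x)$, and sum using Cauchy–Schwarz. Each $y$ lies in $O(r_i^2)$ boxes, so each scale contributes $O_\prec(\|w\|_2\mathcal D(F)^{1/2})$. There are $O(\lambda)$ scales. ∎

Let $\Lambda=B_{\ell^6}$. Let $\mathcal G$ be the event that:

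- any $n$ consecutive diagonal positions inside $\Lambda$ contain a particle;
- the oscillation of $\hat h$ on $\Lambda$ is at most $n$;
- $|\bar J(x)-W_x|\le\ell^{-9}$ for all $x\in B_{\ell^3}$.

This event is overwhelming and depends only on the gradients in $\Lambda$. On $\mathcal G$, for $w$ supported in $B_{\ell^3}$,
$$\langle J,w\rangle=\langle W,w\rangle+O_\prec\big(\|\Delta_1w\|_1+\ell^{-9}\|w\|_1\big).\tag{4.2}$$

Next, put
$$\square h(x)=h(x)-h(x-e_1)-h(x-e_2)+h(x-e),\qquad\partial_e\delta(x)=\delta(x+e)-\delta(x).$$
Define a constant-coefficient difference operator $\mathcal L$ by
$$\langle\hat h,\mathcal L\delta\rangle=\langle\square\hat h,\delta\rangle+\langle D\hat h,\partial_e\delta\rangle.$$
On smooth functions it agrees, up to third derivatives, with
$$\mathcal L_0=-V_1\partial_1^2-V_2\partial_2^2-(V_1+V_2-1)\partial_1\partial_2 .$$
This operator is elliptic, since $V_1+V_2-1=2\sqrt{V_1V_2}\cos\alpha_3$.

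If a ring at $x$ moves a particle, let $x^+$ be the former position of that particle. Sums involving $x^+$ run over such $x$ only.

**Lemma 4.2.** For local $F$ and finitely supported $\delta$,
$$E\big[F\cdot(\langle\hat h,\mathcal L\delta\rangle+\langle J,\partial_e\delta\rangle)\big]=-E\sum_x\delta(x^+)\nabla_xF.\tag{4.3}$$
Moreover,
$$\sum_xE\nabla_xF=0.\tag{4.4}$$

*Proof.* A particle can jump to $x$ from the right exactly when $\square h(x)=1$, and from the left exactly when $\square h(x)=-1$. The map $(h,x)\mapsto(h^x,x^+)$ is a bijection between these two situations. It preserves measure by the Gibbs property. Hence
$$E\sum_x\delta(x^+)F(h^x)=E\Big[F\sum_x\delta(x)1_{\square h(x)=-1}\Big].$$
Telescoping along each segment $S_x$ gives
$$\sum_x\delta(x^+)=\sum_x\delta(x)1_{\square h(x)=1}+\langle j,\partial_e\delta\rangle .$$
Multiply the second identity by $F$, take expectations, and subtract. Since $\sum\partial_e\delta=0$, this gives (4.3).

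Equation (4.4) is the infinitesimal form of Toninelli's stationarity theorem [T]. To derive it here, take $\delta$ to be a smooth cutoff at scale $\ell$, equal to one on $B_\ell$, and let $\ell\to\infty$.

The term $\langle\hat h,\mathcal L\delta\rangle$ is a sum of $O(\ell^2)$ centred edge variables with coefficients $O(1/\ell)$. By the determinantal formula, each variable has covariance $O(\ell^{-2})$ with $F$. The term $E[F\langle J,\partial_e\delta\rangle]$ is $O_\prec(1/\ell)$, by Proposition 3.1 with $r=\lfloor\ell/2\rfloor$ and the bound $\|\Delta_1\partial_e\delta\|_1=O(1/\ell)$. So the left side of (4.3) tends to zero. Dominated convergence on the right gives (4.4). ∎

## 5. A static bump

Fix a smooth function $0\le\beta\le1$, supported in the unit disc, with $\beta(0)=1$. Choose it radial in linear coordinates in which $\mathcal L_0=-\Delta$, with derivative bounds uniform in $\rho$.

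Fix a sign and put $A=\lambda^3$. For $z\in\mathbb R^2$ with $|z|\le\ell^2$, define
$$\psi_z(x)=\pm A\beta\Big(\frac{x-z}\ell\Big),\qquad X_z=\frac{\langle\hat h,\mathcal L\psi_z\rangle}v,\qquad d\nu_z=\frac{e^{X_z}}{Z_z}\,d\pi_\rho ,$$
where $Z_z=Ee^{X_z}$. Let $m_z$ be the average of $\hat h$ with weights proportional to $\beta((x-z)/\ell^2)$.

After summation by parts, $X_z$ is a linear statistic of the centred $\eta_1,\eta_2$ with coefficients $O(A/\ell)$. Jensen's inequality and (2.3) give
$$Z_z\ge1,\qquad Ee^{4X_z}\le e^{C\lambda^7}=e^{o(n)}.\tag{5.1}$$
In particular, overwhelming events remain overwhelming under $\nu_z$.

**Proposition 5.1.** With $\nu_z$-probability at least $1-e^{-\lambda^2/2}$,
$$|\hat h(x)-m_z-\psi_z(x)|\le4\lambda^2\qquad\text{for all }|x-z|\le4\ell .$$

*Proof.* Fix $x$ and let $s=\ell^{1/10}$.

**Scales above $s$.** Let $\beta_s$ be the probability density proportional to $\beta((\cdot-x)/s)$. By Newton's theorem, the equation $\mathcal L_0\delta=\beta_s-\beta_{\ell^2}$ has a solution supported within distance $\ell^2$ of $x$. It satisfies
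$$|\delta|\le C\lambda,\qquad|\nabla^k\delta(y)|\le C(s+|y-x|)^{-k}\quad(1\le k\le3).$$
Hence $\mathcal L\delta$ and $\mathcal L^*\delta$ differ from $\beta_s-\beta_{\ell^2}$ by $O(1/s)$ in the norm $\|\cdot\|_1$.

Put $Y=\langle\hat h,\mathcal L\delta\rangle$. Since $\mathcal L\delta$ has sum zero and $\|\mathcal L\delta\|_1\le C$, convexity and (2.2) give $Ee^{\pm4Y}\le\ell^C$.

For $|\theta|\le1$, let $E_\theta$ be expectation under the probability density $F$ proportional to $e^{X_z+\theta Y}=e^{\langle\hat h,f\rangle}$. Here $f=\mathcal L(\psi_z/v+\theta\delta)$ satisfies
$$\|f\|_1\le CA,\qquad\|f\|_\infty\le Cs^{-2},\qquad\|f\|_2+\|\nabla f\|_1\le C/s .$$
By (5.1), $EF^2=e^{o(n)}$. The random quantities estimated below have $L^4(\pi_\rho)$ norm $e^{o(n)}$. By Hölder's inequality, $\mathcal G^c$ contributes only $O(e^{-cn})$ to their $E_\theta$-expectations.

Write $f(S)=\sum_{y\in S}f(y)$. A ring at $u$ multiplies $F$ by $e^{-f(S_u)}$. On $\mathcal G$, we have $f(S_u)=o(1)$ and $\sum_uf(S_u)^2\le n^2\|f\|_2^2$. Therefore
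$$\mathcal D(\sqrt F)=E_\theta\sum_u\big(e^{-f(S_u)/2}-1\big)^2\prec s^{-2}.$$
Apply (4.3), expand the exponential, and replace $\delta(u^+)$ by $\delta(y)$ for $y\in S_u$. This gives
$$E_\theta Y=-E_\theta\langle J,\partial_e\delta\rangle+E_\theta\langle j,\delta f\rangle+O_\prec(1/s).$$

Both $w=\partial_e\delta$ and $w=\delta f$ satisfy $\|w\|_2\prec1$ and $\|\Delta_1w\|_1\prec1/s$. By (4.2), and (4.1) applied to $\sqrt F$, we get $E_\theta\langle J,w\rangle\prec1/s$ for both. On $\mathcal G$ we also have $\langle D\hat h,\delta f\rangle\prec\|\nabla(\delta f)\|_1\prec1/s$. Since $j=v+J+D\hat h$,
$$E_\theta Y=v\langle\delta,f\rangle+o(1)=\langle\mathcal L^*\delta,\psi_z\rangle+O(\lambda)=\psi_z(x)+O(\lambda).$$

Now $E_\theta Y$ is the derivative in $\theta$ of $\log E_{\nu_z}e^{\theta Y}$. Integrating gives $E_{\nu_z}e^{\pm(Y-\psi_z(x))}\le\ell^C$. Hence
$$\nu_z\big(|Y-\psi_z(x)|>\lambda^2\big)\le\ell^Ce^{-\lambda^2}.\tag{5.2}$$
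On $\mathcal G$, moreover,
$$Y=\hat h(x)-m_z+\langle\hat h-\hat h(x),\beta_s\rangle+o(1).\tag{5.3}$$

**Scales below $s$.** Let $y,y'$ lie on one row at distance at most $s$. Condition on the exterior of the box of radius $r=\lfloor\sqrt\ell\rfloor$ about $y$. Changing the interior changes $X_z$ by $O(Ar^3/\ell^2)=o(1)$. So the conditional law under $\nu_z$ has density at most 2 with respect to the conditional law under $\pi_\rho$.

Under the latter, the count of $\eta_1$ on the interval $I$ between $y$ and $y'$ has exponential moments
$$\det\big(1+(e^{\pm1}-1)(G+R)\big)_I .$$
The matrix $G_I$ is Hermitian with spectrum in $[0,1]$, so $1+(e^{\pm1}-1)G_I$ has a bounded inverse. By Proposition 3.1, overwhelmingly $R_I$ has trace norm $O_\prec(s^2/r)=o(1)$. The determinant is then at most twice its value for $R=0$. By (2.2),
$$\nu_z\big(|\hat h(y)-\hat h(y')|>\lambda^2\big)\le\ell^Ce^{-\lambda^2}.$$

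The same holds on columns, by exchanging the coordinates. Combine these bounds with (5.2) and (5.3), and take a union bound. ∎

## 6. A travelling bump

We use a finite stationary version of the dynamics, acting on height functions $g$ on $\Lambda$. A nonempty set $S$ is lowered at rate
$$E\big[\#\{x:S_x\cap\Lambda=S\}\ \big|\ \text{gradients in }\Lambda\big].$$
When $x$ and $x-e$ lie in $\Lambda$, the effect of a ring at $x$ is determined by $g$. We realize these moves with the original clocks and rule (1.1). The remaining moves lower diagonal segments starting at the boundary of $\Lambda$, and they use auxiliary randomness.

By (4.4), the marginal of $\pi_\rho$ is stationary for the gradients of this chain. Its Dirichlet form is $\frac12\mathcal D$.

**Proposition 6.1.** There is an absolute $\kappa_1$ such that the following holds with $T=\lfloor\ell^2/n^{\kappa_1}\rfloor$. For either sign, the chain has an initial law under which, with probability at least $1-e^{-\lambda^2/3}$,
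$$|g_t(x)-\rho\cdot x+vt-\psi_{Vt}(x)|\le5\lambda^2\qquad\text{for all }0\le t\le T,\ |x-Vt|\le3\ell .$$

*Proof.* First run the stationary chain, with law $\mathbb P$. Its total jump rate has $L^2$ norm at most $C|\Lambda|$. By stationarity, the expected flux into $\mathcal G^c$ equals the expected flux out of it. This is at most $C|\Lambda|\,\pi_\rho(\mathcal G^c)^{1/2}$. So overwhelmingly the chain stays in $\mathcal G$ until time $\ell^2$.

We claim that, for each fixed $t\le T$, overwhelmingly
$$|X_{Vt}(g_t)-X_0(g_0)|\le1,\qquad|m_{Vt}(g_t)+vt-m_0(g_0)|\le1.\tag{6.1}$$
Both quantities are increments of $\langle\hat g_t+vt,f_t\rangle$. In the first case $f_t=\mathcal L\psi_{Vt}/v$, and in the second $f_t$ is the weight defining $m_{Vt}$. In both cases $\sum_xf_t(x)$ is constant in $t$, and Taylor's formula gives
$$\|f_t\|_1\prec1,\qquad\|f_t\|_2\prec\ell^{-1},\qquad\|f_t\|_\infty+\|\Delta_1f_t\|_1+\|\partial_tf_t-D^*f_t\|_1\prec\ell^{-2}.$$

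While the chain is in $\mathcal G$, boundary moves do not meet the support of $f_t$. By (4.2), the drift of $\langle\hat g_t+vt,f_t\rangle$ is then
$$\langle\hat g_t,\partial_tf_t-D^*f_t\rangle-\langle J,f_t\rangle=-\langle W,f_t\rangle+O_\prec(\ell^{-2}).$$
For large $\kappa_1$, the error term integrates to $o(1)$.

Let $M_t$ be the martingale part, stopped on leaving $\mathcal G$. Its jumps and the rate of its predictable quadratic variation are both $O_\prec(\ell^{-2})$. The exponential martingale gives $\mathbb Ee^{\pm nM_t}\le2$ for large $\kappa_1$.

For the main term we use the Feynman–Kac bound [KL, Appendix 1, Lemma 7.2], which does not require reversibility. For a time-dependent potential $U_u$ it states that
$$\log\mathbb E\exp\int_0^tU_u(g_u)\,du\le\int_0^t\sup_{EF^2=1}\big\{E[U_uF^2]-\tfrac12\mathcal D(F)\big\}\,du .$$
Take $U_u=\pm n\langle W,f_u\rangle$. By (4.1), the supremum is $O_\prec(\ell^{-2})$. So the right side is at most one for large $\kappa_1$. The exponential Chebyshev inequality now proves (6.1).

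Let $d\mathbb Q=Z_0^{-1}e^{X_0(g_0)}d\mathbb P$. This changes only the initial law. By (5.1), the exceptional event in (6.1) remains negligible after weighting by either $e^{X_0(g_0)}$ or $e^{X_{Vt}(g_t)}$. Outside that event, the two weights differ by a factor less than 3. Therefore $Z_{Vt}\le3Z_0$, and
$$\mathbb Q(g_t\in\mathcal B)\le9\,\nu_{Vt}(\mathcal B)+e^{-cn}$$
for every event $\mathcal B$ depending on the gradients in $\Lambda$.

Apply Proposition 5.1 and the second part of (6.1) at all integer times. Then subtract the integer $\lfloor m_0(g_0)\rfloor$ from all heights. Heights are nonincreasing in time, and the target profile changes by $O(1)$ in unit time. So the estimate extends to all $t\le T$. ∎

## 7. Proof of the theorem

Constants may now depend also on $\tau$ and $b$. Put $u(x,t)=L\phi(x/L,t/L)$.

### Localization

Let $h_t$ be the process that starts from $H(\cdot,0)$ and uses only the clocks in $B_N$, where $N=\lceil L^4\rceil$.

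The initial particle spacings are bounded. For such data, [LT, Proposition 5.12] states that deleting clocks farther than $Cm$ from $x$ leaves $H(x,t)$ unchanged for $t\le cm$, except with probability $Ce^{-cm}$. So it suffices to prove the theorem for $h$.

For $t\le\tau L$ we have the deterministic bounds
$$h_t\le h_0,\qquad |h_0-u(\cdot,t)|\le CL,\qquad h_t=h_0\ \text{ outside }B_{CN}.\tag{7.1}$$
To see the last one, suppose that a ring at $x\in B_N$ lowers $x+ke$. The height at $x'=x-(2N+1)e$ never changes. Therefore
$$h_0(x')+k\le h_t(x+ke)\le h_0(x')+(1-c)(k+2N+1)+1,$$
which gives $k\le CN$.

### A maximum principle

Let $L^{1/4}\le\ell\le L^{1/2}$, with $\lambda,A,T$ as above. Construct the bumps of Proposition 6.1, using the same clocks as $h$ inside $B_N$, for:

- both signs;
- all slopes in an $\ell^{-3}$-net of $\mathcal A$;
- all initial centres in $B_{2L^5}$;
- all starting times $t_1\in T\mathbb Z\cap[0,\tau L]$.

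All of them satisfy their estimates, except with probability $e^{-c(\log L)^2}$. We work on this event, for two values of $\ell$ specified below. The rest of the proof is deterministic.

Fix a starting time $t_1$ and let $t_0\in[t_1,t_1+T]$. Call a continuous function $w$ an *upper barrier at $(x_0,t_0)$* if, for some $\rho_0\in\mathcal A$, we have $w\le\Pi+\lambda$ on the tube
$$t_1\le t\le t_0,\qquad|x-x_0-V(\rho_0)(t-t_0)|\le4\ell,$$
where
$$\Pi(x,t)=w(x_0,t_0)+\rho_0\cdot(x-x_0)-v(\rho_0)(t-t_0).$$
A *lower barrier* satisfies $w\ge\Pi-\lambda$ instead.

**Lemma 7.1.** Let $w$ be continuous on $\mathbb R^2\times[t_1,t_2]$, where $t_2\le t_1+T$.

1. Suppose $h\le w$ at time $t_1$. Suppose that, at any point $(x_0,t_0)$ where $h\ge w+A/2$, we have $x_0\in B_{N/2}$ and $w$ is an upper barrier. Then $h<w+A/2$ throughout.
2. Suppose $h\ge w$ at time $t_1$. Suppose that, at any point $(x_0,t_0)$ where $h\le w-A/2$, we have $x_0\in B_{L^5}$ and $w$ is a lower barrier. Then $h>w-A/2$ throughout.

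*Proof.* For part 1, suppose the conclusion fails, and let $(x_0,t_0)$ be a first point of failure. Up to time $t_0$ we have $h\le w+A/2+1$.

Choose a negative bump whose slope is within $\ell^{-3}$ of $\rho_0$ and whose centre stays within $O(1)$ of the axis of the tube. Let $z_t$ be its centre. After an integer vertical shift,
$$g_t(x)=\Pi(x,t)+\tfrac54A-A\beta((x-z_t)/\ell)+O(\lambda^2)\qquad\text{for }|x-z_t|\le3\ell .$$
At time $t_1$ we have $h\le g$ on this whole disc. On the shell $\ell\le|x-z_t|\le3\ell$ we have $h\le g$ at all times up to $t_0$.

A first failure of $h\le g$ in the disc would therefore occur when $g$ jumps at a site $y$ with $|y-z_t|<\ell$. Along the lowered segment, $g$ increases by one at each step, whereas $\Pi$ increases by at most $1-c$. So the segment has length $O(A)$. The jump is thus caused by an original clock near $y$, which also acts on $h$. Rule (1.1) is monotone, so the order is preserved.

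Hence $h_{t_0}(x_0)\le g_{t_0}(x_0)=w(x_0,t_0)+A/4+O(\lambda^2)$, a contradiction.

For part 2, use a positive bump with $g=\Pi-\frac54A+A\beta+O(\lambda^2)$. A first failure of $h\ge g$ would occur when a clock $x$ lowers $h$ at a site $y$ with $|y-z_t|<\ell$.

If $|x-z_t|\le2\ell$, that clock also acts on $g$, and monotonicity applies. Otherwise the lowered segment contains a site $y-ie$ in the shell. After the jump,
$$h_t(y)=h_t(y-ie)+i\ge g_t(y-ie)+i\ge g_t(y).$$
So the order is again preserved, and we obtain the same contradiction. ∎

### Proof of (a)

Let $\mathsf S_t$ be the viscosity semigroup of (1.2). It is monotone and commutes with translations and additive constants. It therefore preserves the class of functions with gradient in $\mathcal A$.

We recall two facts from the method of characteristics.

- For a $C^{1,1}$ solution, the gradient is constant along characteristics. These are straight lines of velocity $V(\rho)$, along which the solution equals its tangent plane.
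- If $\nabla Q$ takes values in $\mathcal A$ and is $\varepsilon^{-1}$-Lipschitz, then $\mathsf S_tQ$ is such a solution for $t\le c\varepsilon$. Its spatial gradient is $2\varepsilon^{-1}$-Lipschitz.

Take $\ell=L^{1/4}$ and $\varepsilon=\ell^2$. Define
$$f_\varepsilon(x)=\inf_y\Big\{f(x+y)+\frac{|y|^2}{2\varepsilon}\Big\},\qquad f^\varepsilon=-(-f)_\varepsilon .$$
These operations preserve the same class of functions and change them by $O(\varepsilon)$. Only $|y|\le C\varepsilon$ matters in the infimum.

By the Lasry–Lions theorem [LL], the function $Q=(f_{2\varepsilon})^\varepsilon$ has an $\varepsilon^{-1}$-Lipschitz gradient. The definitions give
$$Q\le f_\varepsilon,\qquad f_{2\varepsilon}\le Q_\varepsilon .$$
This use of $Q$ is modelled on Ilmanen's insertion lemma; see [B]. Monotonicity gives $\mathsf S_t(f_\varepsilon)\le(\mathsf S_tf)_\varepsilon$, and hence
$$(\mathsf S_tQ)_\varepsilon\le(\mathsf S_tf)_{2\varepsilon}.\tag{7.2}$$

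Put $p(x)=|x|/L^2$ and $c_k=C\varepsilon+kA/2$. We prove by induction on $k$ that
$$h_t\le u(\cdot,t)_{2\varepsilon}+p+c_k\qquad\text{for }t\le\min(kT,\tau L).$$
This holds for $k=0$. For the inductive step, take $t_1=kT$ and $f=u(\cdot,t_1)$. For each $|y|\le C\varepsilon$, set
$$w(x,t)=(\mathsf S_{t-t_1}Q)(x+y)+\frac{|y|^2}{2\varepsilon}+p(x)+c_k .$$
At time $t_1$ we have $h\le w$, because $f_{2\varepsilon}\le Q_\varepsilon$.

Since $T\ll\varepsilon=\ell^2$, the first term of $w$ is within $O(1)$ of its tangent plane on the tube around any characteristic. The function $p$ varies by $o(1)$ on such a tube. So $w$ is an upper barrier everywhere.

Also $|w-p-u|\le CL$. By (7.1), the inequality $h\ge w$ forces $|x|\le CL^3$. Lemma 7.1 now gives $h\le w+A/2$. Taking the infimum over $y$ and using (7.2) completes the induction.

The lower bound is symmetric: exchange the two convolutions and replace $p$ by $-p$. By (7.1), a failure outside $B_{L^5}$ is impossible, so part 2 of the lemma applies.

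There are $O_\prec(\sqrt L)$ steps. Thus, for an absolute $\kappa_2$,
$$|h_t(x)-u(x,t)|\le\sqrt L(\log L)^{\kappa_2}+|x|/L^2\qquad(x\in\mathbb Z^2,\ t\le\tau L).\tag{7.3}$$
This proves (a).

### Proof of (b)

Now take $\ell=\sqrt L/(\log L)^{\kappa_2+1}$. Let $\gamma$ be the characteristic of a $b$-regular point $(\xi,t_*)$. For a large constant $M$, put
$$p(x,t)=e^{Mt/L}\,\frac{|x-L\gamma(t/L)|}{\ell}.$$
We prove by induction on $k$ that
$$|h-u|\le p+1+kA/2\qquad\text{for }t\le\min(kT,Lt_*).\tag{7.4}$$
This holds for $k=0$. For the inductive step we apply Lemma 7.1 to $w=u\pm(p+1+kA/2)$.

At a possible point of failure $(x_0,t_0)$ we have $p\le|h-u|$. By (7.3), this forces
$$|x_0-L\gamma(t_0/L)|\le2L/\log L .$$
Take $\rho_0=\nabla u(x_0,t_0)$. Since $T+\ell=o(L)$, the corresponding tube lies in the region where $u$ is $C^{1,1}$, and its axis is a characteristic. So $u$ is within $O(\ell^2/L)$ of its tangent plane on the tube.

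The velocities of the axis and of $L\gamma(\cdot/L)$ differ by at most $C/L$ times the distance between the two curves. For $M\ge C$, the function $p$ is therefore nondecreasing in time along the axis. It is also $O(1/\ell)$-Lipschitz in space. Hence $p\le p(x_0,t_0)+O(1)$ on the tube.

Thus the two functions $w$ are respectively upper and lower barriers at $(x_0,t_0)$. Lemma 7.1 gives (7.4).

The number of steps is now at most $1+\tau L/T\prec1$, and $p(\lfloor L\xi\rfloor,Lt_*)=o(1)$. So (7.4) gives (b). The event on which we worked does not depend on $\gamma$, so the bound holds simultaneously at all $b$-regular points. ∎

## References

[B] P. Bernard, *Lasry–Lions regularization and a lemma of Ilmanen*, Rend. Semin. Mat. Univ. Padova 124 (2010).

[BF] A. Borodin, P. L. Ferrari, *Anisotropic growth of random surfaces in 2+1 dimensions*, Comm. Math. Phys. 325 (2014).

[CF] S. Chhita, P. L. Ferrari, *A combinatorial identity for the speed of growth in an anisotropic KPZ model*, arXiv:1508.01665.

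[CFT] S. Chhita, P. L. Ferrari, F. L. Toninelli, *Speed and fluctuations for some driven dimer models*, arXiv:1705.07641.

[CMT] P. Caputo, F. Martinelli, F. L. Toninelli, *Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach*, Comm. Math. Phys. 311 (2012).

[GJ] P. Gonçalves, M. Jara, *Nonlinear fluctuations of weakly asymmetric interacting particle systems*, Arch. Ration. Mech. Anal. 212 (2014).

[HKPV] J. B. Hough, M. Krishnapur, Y. Peres, B. Virág, *Determinantal processes and independence*, Probab. Surv. 3 (2006).

[K] R. Kenyon, *Local statistics of lattice dimers*, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997).

[KL] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).

[LeT] V. Lerouvillois, F. L. Toninelli, *Hydrodynamic limit for a 2D interlaced particle process*, arXiv:2003.08161.

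[LL] J.-M. Lasry, P.-L. Lions, *A remark on regularization in Hilbert spaces*, Israel J. Math. 55 (1986).

[LT] M. Legras, F. L. Toninelli, *Hydrodynamic limit and viscosity solutions for a 2D growth process in the anisotropic KPZ class*, arXiv:1704.06581.

[T] F. L. Toninelli, *A (2+1)-dimensional growth process with explicit stationary measures*, arXiv:1503.05339.

[Wi] D. B. Wilson, *Mixing times of lozenge tiling and card shuffling Markov chains*, Ann. Appl. Probab. 14 (2004).

[Wo] D. E. Wolf, *Kinetic roughening of vicinal surfaces*, Phys. Rev. Lett. 67 (1991).

[Y] H.-T. Yau, *Relative entropy and hydrodynamics of Ginzburg–Landau models*, Lett. Math. Phys. 22 (1991).
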